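\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Hirzebruch property in positive characteristic\\ and the smallest blocking sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An arrangement of $3n$ lines in a projective plane has Hirzebruch property if every line carries exactly $n+1$ intersection points. Panov classified such arrangements over $\mathbb R$. We classify them over all fields of characteristic $p\ge 2n-1$, and of characteristic zero: they are reflection arrangements. The borderline case $p=2n-1$ gives, for every prime $p\ge5$, the list of non-trivial blocking sets of the minimal size $3(p+1)/2$ in $PG(2,p)$. These are the projective triangle and two sporadic sets, for $p=7$ and $p=13$.
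\end{abstract}

\section{Introduction and the main result}

We prove the following theorem.

\begin{theorem}\label{main}
Let $n\ge 3$ and let $K$ be an algebraically closed field of characteristic $p\ge 2n-1$ or $0$. Let $\A$ be an arrangement of $3n$ lines in $KP^2$, each of which meets the others in exactly $n+1$ points. Then $\A$ is the set of mirrors of a finite reflection group whose order is invertible in $K$. Up to a projective transformation, $\A$ is one of the following, and all of these occur.
\begin{enumerate}
\item The Ceva arrangement $(x^n-y^n)(y^n-z^n)(z^n-x^n)=0$.
\item The extended Ceva arrangement $xyz(x^{n-1}-y^{n-1})(y^{n-1}-z^{n-1})(z^{n-1}-x^{n-1})=0$.
\item The Hesse $(n=4)$, icosahedral $(n=5)$, Klein $(n=7)$, extended Hesse $(n=7)$ or Valentiner $(n=15)$ arrangement.
\end{enumerate}
\end{theorem}

The arrangements in the last item come from the Shephard--Todd groups $G_{25}$, $G_{23}$, $G_{24}$, $G_{26}$, $G_{27}$, realised over $K$. The values $n=1,2$ give just the triangle and the six lines joining four general points.

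The condition in the theorem is known as {\it Hirzebruch property}. Hirzebruch \cite{Hir} observed that over $\mathbb C$ it holds for all the arrangements listed above, and asked whether there are others. Panov \cite{P2} proved, using the polyhedral K\"ahler metrics of \cite{P1}, that there are exactly four real arrangements with this property. Subsequent work on the real case includes a Euclidean approach \cite{dB}, a correspondence between weighted arrangements and $\vee$-systems \cite{dBPV}, and finiteness results for weighted arrangements \cite{dBV,P3}. Theorem \ref{main} contains Panov's theorem, since the only real arrangements in the list are the icosahedral one and the extended Ceva arrangement with $n=3$. For $K=\mathbb C$ it answers Hirzebruch's question. Its main point is that it holds in positive characteristic, where metrics are not available, under a linear bound on $p$. The statement fails for $p=n$, see Section \ref{discussion}.

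The extreme case $p=2n-1$ is related to a classical problem of finite geometry. A {\it non-trivial blocking set} in the plane $PG(2,p)$ over $\mathbb F_p$ is a set of points that meets every line and contains no line. Blokhuis \cite{B} proved that for an odd prime $p$ such a set has at least $3(p+1)/2$ points. This bound is attained by the {\it projective triangle}, the set dual to the extended Ceva arrangement with $n=(p+1)/2$. Lov\'asz and Schrijver \cite{LS} proved that it is the only set of this size with $(p+3)/2$ collinear points. Blokhuis, Brouwer and Wilbrink \cite{BBW} found all the sets of this size for $p<41$. We find them for all $p$.

\begin{theorem}\label{blocking}
Let $p\ge 5$ be a prime. Up to a projective transformation, the non-trivial blocking sets of size $3(p+1)/2$ in $PG(2,p)$ are the projective triangle, the dual of the Hesse arrangement for $p=7$, and the dual of the extended Hesse arrangement for $p=13$.
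\end{theorem}

{\bf About the proof.} In Section \ref{secnet} we show that the intersection points of $\A$ lie on a net of curves of degree $n+1$. In Section \ref{secpoles} this net is used to attach to each line a point, its {\it pole}. The poles satisfy the relations of a Dunkl system \cite{CHL}, or of a $\vee$-system \cite{V}, and they replace the metric. It turns out that either $\A$ is preserved by the involutions determined by its lines and their poles, or the net defines a foliation of degree $n$ tangent to all the lines. Over $\mathbb C$ such foliations are the reduced convex foliations of \cite{MP}. The second case is treated in Section \ref{secline}. We expand the net in powers of the equation of one line, and prove that all the exponents describing the arrangement are multiples of the smallest one. This gives a reflection in that line.

\section{A net of curves through the vertices}\label{secnet}

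From now on $K$, $n$ and $\A$ are as in Theorem \ref{main}. The integers $1,\dots,2n-2$, and in particular $1,\dots,n+1$, are invertible in $K$. We write $a\equiv b$ to stress that numbers are compared in $K$.

Points and lines are viewed as subspaces of $V=K^3$, and a point is often identified with a vector spanning it. A line $L\in\A$ has equation $\ell_L$, and $Q=\prod\ell_L$. Intersection points are called {\it vertices}. We denote by $m_q$ the number of lines through a vertex $q$, and by $Q_q$ the product of their equations. A vertex is {\it double} if $m_q=2$. Hirzebruch property gives
\begin{equation}\label{count}
m_q\le n+1,\qquad \sum_{q\in L}(m_q-2)=2n-2\quad\text{for all } L\in\A .
\end{equation}
Let $U$ be the space of forms of degree $n+1$ vanishing at all the vertices.

\subsection{Doubly tangent vector fields}

A vector field $\theta$ is {\it doubly tangent} to an arrangement if $\ell^2$ divides $\ell(\theta)$ for the equation $\ell$ of each line. Such fields were studied for Coxeter arrangements by Solomon and Terao \cite{SoT}. In characteristic zero the degrees in the next lemma are known, see \cite{WY}.

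\begin{lemma}\label{local}
Consider $m$ lines through the origin of $K^2$, $2\le m\le n+1$, with equation $R(x,y)=0$. Put $\varepsilon=(x\,dy-y\,dx)/R$. The module of doubly tangent fields has a basis of two fields of degree $m$, dual to the forms $\partial_x\varepsilon$, $\partial_y\varepsilon$.
\end{lemma}

\pf Near a non-zero point of a line $\ell=0$ the dual module is generated by regular forms and $d\ell/\ell^2$. It contains $\partial_x\varepsilon$ and $\partial_y\varepsilon$, and the determinant of these two forms is $(1-m)/R^2$. So they are a frame of the dual module outside the origin. The dual frame is homogeneous of degree $m$ and regular outside the origin. Hence it is polynomial, and it is a basis.
\epf

\begin{lemma}\label{atleast}
We have $\dim U\ge 3$.
\end{lemma}

\pf Let $\mathcal D$ be the sheaf of doubly tangent fields of degree $2n-3$, that is, the kernel of the map $V\otimes\mathcal O(2n-3)\to\bigoplus_L\mathcal O_{2L}(2n-3)$. The cokernel is supported at the vertices. By Lemma \ref{local}, its length at a vertex of multiplicity $m$ is $(m-2)+\sum_{i=1}^{m-1}(2m-2i-2)=m(m-2)$. By (\ref{count}) these lengths add up to $3n(2n-2)$, and so
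$$\chi(\mathcal D)=3(n-1)(2n-1)-3n(4n-5)+3n(2n-2)=3 .$$

We claim that $H^0(\mathcal D)=0$. Otherwise take a non-zero homogeneous doubly tangent field $\theta$ of the least degree $d\le 2n-3$. By Lemma \ref{local} the form $\ell_L(\theta)/\ell_L^2$ has multiplicity at least $m_q-2$ at each vertex $q\in L$. By (\ref{count}) it vanishes on $L$. Thus $\ell_L^3$ divides $\ell_L(\theta)$ for all $L$, and the partial derivatives of $\theta$ are doubly tangent. They vanish by minimality. By Euler's formula $\theta$ is constant, and hence zero.

Therefore $h^2(\mathcal D)\ge 3$. By Serre duality there are three independent rational $1$-forms $\eta$ on $V$, with coefficients of degree $-2n$, that are regular on all local doubly tangent fields. Let $E$ be the Euler field. Then $Q\eta(E)$ is a polynomial of degree $n+1$. It vanishes at the vertices, because in Lemma \ref{local} the values of $R\,\partial_x\varepsilon$ and $R\,\partial_y\varepsilon$ on the Euler field are linear forms.

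It remains to see that $\eta(E)=0$ implies $\eta=0$. In this case $\eta$ has simple poles, so $Q\eta$ has polynomial coefficients of degree $n$ and is proportional to $d\ell_L$ along each $L$. Hence $Q\eta$ vanishes at all the vertices, then on all the lines, and so identically.
\epf

\subsection{Restriction to a line}

Consider an $r$-dimensional space of binary forms of degree $n$, and let $o_0<\dots<o_{r-1}$ be its orders of vanishing at a point. As $n!$ is invertible, the Wronskian is non-zero, and the sum of $\sum_i(o_i-i)$ over all points is $r(n+1-r)$.

\begin{lemma}\label{wronski}
Suppose that a space of forms of degree $n$ on $L\in\A$ has dimension $r\ge2$, and that $o_1\ge m_q-1$ at each vertex $q\in L$. Then $r=2$, and the orders are $(0,m_q-1)$ at the vertices and $(0,1)$ elsewhere.
\end{lemma}

\pf By (\ref{count}) we have $(r-1)(2n-2)\le r(n+1-r)$. This is false for $r\ge3$ and is an equality for $r=2$.
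\epf

Let $U_L\subset U$ consist of the forms vanishing on $L$, and let $U_q\subset U$ consist of the forms singular at a vertex $q$.

\begin{proposition}\label{net}
The spaces $U$, $U_L$, $U_q$ have dimensions $3$, $2$, $1$. The map $G\mapsto (G/\ell_L)|_L$ identifies $U_L$ with a pencil as in Lemma \ref{wronski}. The space $U_q$ is spanned by a form $Q_qR_q$ with $R_q(q)\ne0$.
\end{proposition}

\pf A form in $U$ has $n+1$ prescribed zeros on each line. So $U_L$ has codimension at most one in $U$, and every form in $U_q$ is divisible by $Q_q$. If $\ell_L^2$ divides $G\in U$, then $G$ is singular at all the vertices on $L$, so $Q$ divides $G$ and $G=0$. Thus the map in the statement is injective. For $q\in L$ the space $U_q$ has codimension at most one in $U_L$, and its image vanishes to order $m_q-1$ at $q$. Now apply Lemmas \ref{atleast} and \ref{wronski}.
\epf

\section{Poles}\label{secpoles}

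\subsection{Two systems of projectors}

\begin{lemma}\label{pole}
For each $L\in\A$ there is a unique vector $e_L$ such that $\ell_L(e_L)=1$ and $\partial_{e_L}(G/\ell_L)=0$ on $L$ for all $G\in U_L$. For every vertex $q\in L$ we have $\partial_{e_L}(Q_q/\ell_L)=0$ on $L$.
\end{lemma}

\pf Choose coordinates $(x_1,x_2,y)$ with $y=\ell_L$, and a basis $yA,yB$ of $U_L$. Write $A=A_0+yA_1+\dots$ and $B=B_0+yB_1+\dots$. The Jacobian $W$ of $A_0,B_0$ has zeros of order $m_q-2$ at the vertices and no other zeros. Taking $yA=Q_qR_q$, we see that $A_0B_1-A_1B_0$ vanishes to order at least $m_q-2$ at $q$. So this form of degree $2n-1$ is $W$ times a linear form.

Replacing $\partial_y$ by $\partial_y+v$, $v\in L$, adds $\frac1nW\det(x,v)$ to it. Hence $A_0B_1=A_1B_0$ for exactly one choice of $\partial_y$. Since $A_0$ and $B_0$ are coprime, this equality means that $A_1=B_1=0$.

Finally, the logarithmic derivatives of $Q_q/\ell_L$ and $R_q$ along $e_L$ add up to zero on $L$. The first one either vanishes or has a pole at $q$, while the second one is regular at $q$.
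\epf

We call $e_L$ the {\it pole} of $L$, and denote by $P_L=e_L\otimes\ell_L$ the projector onto $e_L$ along $L$. The last claim of the lemma says that in $V/q$ the pole is the {\it barycentre} of the $m_q-1$ points at which the other lines through $q$ cross the affine line $\ell_L=1$. In particular, if $L\cap M$ is double then $e_L\in M$.

\begin{proposition}\label{projectors}
\begin{enumerate}
\item The poles of the lines through a vertex $q$ span a plane $\Pi_q\subset V$ that does not contain $q$. If $I_q$ is the projector onto $\Pi_q$ along $q$, then
\begin{equation}\label{sum}
\sum_{L\ni q}P_L=\frac{m_q}{2}I_q,\qquad \sum_{L\in\A}P_L=n\cdot{\rm Id}.
\end{equation}
\item For each $L$ there is a non-zero $C_L\in U$, unique up to scale, with $\partial_{e_L}C_L=0$ on $L$. It does not lie in $U_L$.
\item Let $P'_L$ be the projector of $U$ onto $C_L$ along $U_L$. For each vertex $q$ there is an isomorphism $V\to U$ that conjugates $P_L$ to $P'_L$ for all $L\ni q$.
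\end{enumerate}
\end{proposition}

\pf Fix a vertex $q$, put $m=m_q$, and fix an area form $\varpi$ on $V/q$. By Proposition \ref{net} there is a linear map $\xi\mapsto G_\xi$ from $(V/q)^*$ to $U$ with $dG_\xi(q)=\xi$. For $L\ni q$ the form $G_{\ell_L}$ has $n+2$ zeros on $L$, so it lies in $U_L$. Let $x,y$ be coordinates on $V/q$ with $dx\wedge dy=\varpi$. Then $Q_q$ divides $yG_x-xG_y$, and therefore
$$G_x=fx+h\,\partial_yQ_q,\qquad G_y=fy-h\,\partial_xQ_q$$
for some forms $f,h$ on $V$ that do not depend on the choice of $x,y$. Here $\deg f=n$, and $f(q)=1$ if $m\ge3$.

Given $L\ni q$, take $y=\ell_L$, $x=\varpi(\cdot,e_L)$ and $\partial_y=\partial_{e_L}$. By Lemma \ref{pole} we have $Q_q=y(ax^{m-1}+O(y^2))$ with $a\ne 0$, and $\partial_y(G_y/y)=0$ on $L$. It follows that on $L$
\begin{equation}\label{fy}
\partial_yf=a(m-1)x^{m-2}\partial_yh,\qquad \partial_yG_x=am\,x^{m-1}\partial_yh,\qquad \partial_y(Q_qR_q)=ax^{m-1}R_q .
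\end{equation}

1) Let $\pi_{LM}$ be the projector of $V/q$ onto $M$ along $L$. By the barycentre property, $P_L$ induces $\frac1{m-1}\sum_{M}\pi_{LM}$ on $V/q$. Since $\pi_{LM}+\pi_{ML}={\rm Id}$, the sum $\sum_{L\ni q}P_L$ induces $\frac m2{\rm Id}$. If $m\ge3$, then by (\ref{fy}) all the poles lie in $\ker df(q)$, which does not contain $q$. If $m=2$, there are only two poles. This gives $\Pi_q$ and the first identity. Grouping the lines by the vertices on $L$, we get $\ell_L\circ\sum_MP_M=\big(1+\frac12\sum_{q\in L}(m_q-2)\big)\ell_L=n\ell_L$. This gives the second identity.

2) The map $G\mapsto\partial_yG|_L$ is injective on $U_L$. By (\ref{fy}) and Lemma \ref{wronski} it is not injective on $U$.

3) The form $\partial_yG_y$ does not vanish at $q$. So (\ref{fy}) shows that, up to scale,
$$C_L=G_{\varpi(\cdot,e_L)}-\frac{m\,\partial_{e_L}h(q)}{R_q(q)}\,Q_qR_q .$$
The right side is linear in $e_L$, and it defines a map $\Pi_q\to U$. Extend this map to $V$ by $q\mapsto Q_qR_q$. We get an isomorphism that sends $e_L$ to $C_L$ and $L$ to $U_L$.
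\epf

\subsection{A dichotomy}

We call $\A$ {\it foliated} if there is an isomorphism $V\to U$ that conjugates $P_L$ to $P'_L$ for all $L\in\A$.

\begin{proposition}\label{dichotomy}
If $\A$ is not foliated, then every involution ${\rm Id}-2P_L$ preserves $\A$.
\end{proposition}

\pf Let $\mathfrak a_q\subset{\rm End}\,\Pi_q$ be the span of the $P_L$ with $L\ni q$. It contains the identity, so by the Cayley--Hamilton theorem it is closed under the Jordan product $AB+BA$.

Suppose first that $\mathfrak a_q\ne{\rm End}\,\Pi_q$ for all $q$. We show that ${\rm Id}-2P_L$ permutes the lines through each $q\in L$. This is clear for $m_q=2$, so let $m=m_q\ge 3$. There is a traceless $N\neq0$ in ${\rm End}\,\Pi_q$ with $\tr NP_L=0$ for all $L\ni q$. It anticommutes with the involutions ${\rm Id}-2P_L$. If $N$ were nilpotent, its kernel would be an eigenline of all these $P_L$, with eigenvalue $1$ for all but at most one of them. Then (\ref{sum}) would give $m/2\equiv m$ or $m/2\equiv m-1$, which is false. So the involutions are orthogonal reflections for the non-degenerate quadratic form $\varpi(u,Nu)$. By Lemma \ref{pole} the Laplacian of $Q_q$ vanishes on all $m$ lines, hence identically. In isotropic coordinates this means that $Q_q=au^m+bv^m$. Such a set of lines is preserved by the reflection in each of them.

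Suppose now that $\mathfrak a_q={\rm End}\,\Pi_q$ for some $q$. We show that $\A$ is foliated. Let $\mathfrak J\subset {\rm End}\,V\oplus{\rm End}\,U$ be the span of all pairs $(P_L,P'_L)$. Any two lines meet, so by Proposition \ref{projectors} 3) the space $\mathfrak J$ is a Jordan algebra, and $\tr AB=\tr A'B'$ for $(A,A'),(B,B')\in\mathfrak J$.

The image of $\mathfrak J$ in ${\rm End}\,V$ contains all operators that are block diagonal for $V=\Pi_q\oplus q$. Its off-diagonal part is a subspace of $\Pi_q\oplus\Pi_q^*$ invariant under the maps $(v,\xi)\mapsto(Av,\xi A)$. Together with $(v,\xi)$ it contains all $([A,B]v,0)$ and $(0,\xi[A,B])$. So the image is ${\rm End}\,V$, unless $q$ or $\Pi_q$ is invariant under all $P_L$. In the first case the trace of $\sum P_L$ on $q$ gives $n\equiv3n-m_q$. In the second case the trace on $V/\Pi_q$ gives $n\equiv0$ or $n\equiv 1$. Both are impossible.

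Thus $\mathfrak J\to{\rm End}\,V$ is onto. By the equality of traces $\mathfrak J\to{\rm End}\,U$ is injective. Hence $\mathfrak J$ is the graph of a Jordan isomorphism ${\rm End}\,V\to{\rm End}\,U$. Such a map is an isomorphism or an anti-isomorphism of algebras \cite{He}. Ours is multiplicative on the non-commutative subalgebra $\mathfrak a_q$, by Proposition \ref{projectors} 3). So it is an isomorphism, and it is induced by a linear map $V\to U$.
\epf

{\it Until the end of Section \ref{secline} we assume that $\A$ is foliated.} Write the isomorphism as $v\mapsto G_v$. Then $G_v\in U_L$ for $v\in L$, the form $G_q$ spans $U_q$, and we may take $C_L=G_{e_L}$. The form $G_x(x)$ has degree $n+2<3n$ and vanishes on $\A$. Hence
\begin{equation}\label{syzygy}
G_x(x)=0\quad\text{for all } x\in V .
\end{equation}
On the two-dimensional space $L$ define rational $1$-forms $c$, $\rho$, $\delta$ by
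$$c=d\log (C_L|_L),\qquad \rho(v)=-\frac{G_v/\ell_L}{C_L}\Big|_L,\qquad \delta=c-\rho .$$
Their coefficients have degree $-1$ and are regular away from the vertices. By (\ref{syzygy}), at a point $x$ we have $\rho(x)=1$ and $\delta(x)=n$.

\begin{lemma}\label{delta}
Let $q\in L$ be a vertex and let $q,\tau$ be a basis of $L$. The function $\delta(q)$ is regular at $q$. The function $\delta(\tau)$ is regular at $q$ if $m_q\ge3$, and has a simple pole if $m_q=2$. Every line contains a double vertex.
\end{lemma}

\pf By Proposition \ref{net} the function $\rho(q)$ has order exactly $m_q-2$ at $q$. At the point $x=q+s\tau$ we have $s\rho(\tau)=1-\rho(q)$, so $\delta(\tau)-\rho(q)/s$ is regular. This gives the first two claims. The form $\delta$ is non-zero and has coefficients of negative degree, so it has a pole.
\epf

\subsection{The arrangement of poles}

\begin{proposition}\label{distinct}
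Distinct lines of $\A$ have distinct poles in $KP^2$. Three poles are collinear if and only if the three lines are concurrent.
\end{proposition}

\pf Divide the lines into {\it classes} according to their poles. For a class $S$ with pole $a$ we normalise $\ell_M(a)=1$ for $M\in S$, and denote by $N_S(q)$ the number of lines of $S$ through $q$. A {\it chord} is a projective line containing at least two poles. It is {\it thin} if it contains exactly two, and {\it thick} otherwise. We say that a vertex $q$ {\it belongs} to the chord $\Pi_q$. Two lines with distinct poles on a chord meet at a vertex belonging to this chord. Below, sums over $q$ run over the vertices belonging to the chord under consideration.

{\it Thin chords.} Let $S,S'$ be the two classes and $a,a'$ their poles. Applying (\ref{sum}) to $a$ and $a'$, we find that at each vertex belonging to the chord
\begin{equation}\label{thin}
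N_S(q)=N_{S'}(q),\qquad \sum_{M\in S,\ M\ni q}\ell_M(a')=0 .
\end{equation}

{\it Thick chords.} Let $\Pi$ be thick, and let $R\in{\rm End}\,\Pi$ be the sum of $P_M$ over all lines with pole on $\Pi$. Take such a line $L$, in a class $S$. Suppose that $t$ of its vertices belong to $\Pi$, and let $S_L$ be the set of lines of $S$ meeting $L$ at the remaining vertices. Then
$$R=\tfrac12\sum_{q\in L}m_q\cdot{\rm Id}+(1-t)P_L+\sum_{M\in S_L}P_M .$$
So every pole on $\Pi$ is an eigenvector of $R$, and $R$ is scalar. The sum of the last two terms has rank at most one, hence vanishes. That is,
\begin{equation}\label{thick}
t\equiv1+|S_L|,\qquad \sum_{M\in S_L}(\ell_M-\ell_L)=0\ \text{ on }\Pi .
\end{equation}
As $t\le n+1$, we get $t\le1+|S_L|$, that is, $\sum_{q\in L}N_S(q)\le|S|$. Hence $\sum_qN_S(q)^2\le|S|^2$. But $\sum_qN_S(q)N_{S'}(q)=|S||S'|$ for two different classes with poles on $\Pi$. By the Cauchy--Schwarz inequality the functions $N_S$ and $N_{S'}$ are proportional, and $t=1+|S_L|$. In particular, every vertex belonging to a thick chord lies on lines of at least three classes.

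{\it Step 1: a class of concurrent lines has only one element.} Suppose that $|S|\ge2$ and that all lines of $S$ pass through $q$. Let $\Pi\ne\Pi_q$ be a chord through $a$. No two lines of $S$ meet at a vertex belonging to $\Pi$. If $\Pi$ is thin, (\ref{thin}) gives $a'=q$. If it is thick, (\ref{thick}) gives $|S|(\ell_L-\ell_M)=0$ on $\Pi$ for $L,M\in S$. In both cases $\Pi$ is the line $aq$.

A vertex other than $q$ on a line $L\in S$ can belong to $\Pi_q$ only if $\Pi_q$ is thin and $L$ contains its second pole. This happens for at most one $L$. So on some $L\in S$ all the $n$ vertices other than $q$ belong to $aq$. If $aq$ is thin, they are all double, contrary to (\ref{count}). If $aq$ is thick, then $n=t=|S|$. But $m_q\ge|S|+2$ whether $\Pi_q$ is thin or thick, and this contradicts $m_q\le n+1$.

{\it Step 2: a smallest class $S$ has only one element.} The poles span $V$, so $|S|\le n$. Let $a_1,\dots,a_r$ be the second poles on the thin chords through $a$. Summing (\ref{thin}) along a line with pole $a_i$, we see that all $a_i$ lie on the line $\Lambda$ given by the non-zero form $\sum_{M\in S}\ell_M$.

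Each $L\in S$ has a double vertex, and this vertex belongs to a thin chord. So $L$ contains some $a_i$. Suppose that $L$ misses a pole $a_i$, whose class is $S_i$. By (\ref{thin}), each vertex on $L$ belonging to $aa_i$ lies on another line of $S$ that misses $a_i$. The numbers $N_S(q)\ge2$ at these vertices add up to $|S_i|\ge|S|$, so $L$ meets at least $|S|/2$ other lines of $S$ there. Hence $L$ misses at most one $a_i$.

If $r=1$, the lines of $S$ are concurrent. If $r\ge3$, then $S=\{\Lambda\}$. Let $r=2$ and let $L\ne\Lambda$ be in $S$, say $a_1\in L$ and $a_2\notin L$. A line of $S$ missing $a_2$ contains $a_1$. So $a_1$ is the only vertex on $L$ belonging to $aa_2$, and $N_S(a_1)=|S_2|\ge|S|$. Again the lines of $S$ are concurrent, and Step 1 applies.

{\it Step 3.} Let $\{L\}$ be a class with one element, let $S$ be another class, and consider the chord joining their poles. If it is thin, all lines of $S$ contain $e_L$. If it is thick, they all pass through the unique vertex on $L$ belonging to it. By Step 1, $|S|=1$. Thus the poles are distinct. Now $t=1$ for all thick chords, which gives the second claim.
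\epf

\begin{corollary}\label{dual}
Let $q\in L$ be a vertex and let $\tau$ span $L\cap\Pi_q$. The poles of the other lines $M\ni q$ are proportional to vectors $\tau+w_Me_L$, and $\sum w_M=0$.
\end{corollary}

\pf By Proposition \ref{distinct}, the equations $e_L=0$ define an arrangement with Hirzebruch property in the dual plane. The claim is its barycentre property, once we know that its poles are the vectors $\ell_L$. The transposed projectors $\ell_L\otimes e_L$ satisfy (\ref{sum}). On a two-dimensional space, two or three rank one projectors are determined by their distinct kernels and their sum, since up to three nilpotent operators with distinct kernels are independent. So the pole agrees with $\ell_L$ modulo every vertex of multiplicity at most $3$ on the line. There are at least two such vertices, because $\sum_{q\in L}(m_q-4)=-4$.
\epf

\section{Expansion along a line}\label{secline}

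In this section we prove the following proposition.

\begin{proposition}\label{symmetry}
Suppose that $\A$ is foliated and $L\in\A$. There is a root of unity $\zeta\ne1$ such that the reflection ${\rm Id}+(\zeta-1)P_L$ preserves $\A$.
\end{proposition}

\subsection{An associative product}

For $u,v\in V$ define a rational vector field
$$u\circ v=\sum_{M\in\A}\frac{\ell_M(u)\ell_M(v)}{\ell_M}\,e_M .$$
As for $\vee$-systems \cite{V}, this commutative product is associative. Indeed, the commutator of the operators $u\circ$ and $v\circ$ is $\sum_q[\Gamma_q(u),\Gamma_q(v)]$, where $\Gamma_q(u)=\sum_{M\ni q}\ell_M(u)P_M/\ell_M$. The operator $\Gamma_q(u)$ depends only on the class of $u$ in the plane $V/q$, and at a point $x$ we have $\Gamma_q(x)=\frac{m_q}2I_q$. So each commutator vanishes.

Fix $L$, put $e=e_L$, and write points of $V$ as $x+ye$ with $x\in L$. For each vertex $q\in L$ choose a linear form $s_q(x)$ vanishing at $q$, and let $\tau_q\in L\cap\Pi_q$ satisfy $s_q(\tau_q)=1$. For the other lines $M$ through $q$ write
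$$\ell_M=s_q-z_My,\qquad e_M=a_M\tau_q+b_Me .$$
The barycentre property for $L$ and for $M$ reads
\begin{equation}\label{ab}
\sum_Mz_M=0,\qquad b_M=\frac1{m_q-1}\sum_{M'\ne M}\frac1{z_{M'}-z_M},\qquad a_M=1+z_Mb_M .
\end{equation}
Put $S_i=S_i(q)=\sum z_M^i$, $\mu_i=\sum a_Mz_M^i$ and $\beta_i=\sum b_Mz_M^{i+1}=\mu_i-S_i$. From (\ref{ab}) we get $\sum b_M=0$, $\mu_0=m_q/2$, and
\begin{equation}\label{mu}
2(m_q-1)\mu_i=(i+1)S_i-\sum_{0<a<i}S_aS_{i-a}\qquad(i\ge1).
\end{equation}
In particular $\mu_1=\beta_1=0$. For $u,v\in L$ we have the following expansions, where $q$ runs over the vertices on $L$:
\begin{align*}
e\circ e&=\frac ey+\sum_q\Big(\sum_{i\ge1}\frac{\beta_iy^{i-1}}{s_q^i}\,e+\sum_{i\ge2}\frac{\mu_iy^{i-2}}{s_q^{i-1}}\,\tau_q\Big),\\
e\circ v&=-\sum_qs_q(v)\Big(\sum_{i\ge0}\frac{\beta_iy^i}{s_q^{i+1}}\,e+\sum_{i\ge1}\frac{\mu_iy^{i-1}}{s_q^i}\,\tau_q\Big),\\
u\circ v&=\sum_qs_q(u)s_q(v)\sum_{i\ge0}\Big(\frac{\beta_iy^{i+1}}{s_q^{i+2}}\,e+\frac{\mu_iy^i}{s_q^{i+1}}\,\tau_q\Big).
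\end{align*}
Introduce on $L$
$$F_i=\sum_q\frac{\mu_i\,\tau_q}{s_q^{i-1}},\qquad \omega=\sum_q\frac{m_q-2}2\,\frac{ds_q}{s_q},\qquad u*v=\sum_q\frac{m_q}2\,\frac{s_q(u)s_q(v)}{s_q}\,\tau_q .$$
At $y=0$ we have $e\circ v=\omega(v)e$ and $u\circ v=u*v$. Since $c=\sum ds_q/s_q$, the trace of the operator $v*$ on $L$ is $\omega(v)+c(v)$.

Put $Q'=Q/y$ and $h=C_L/Q'$. For a function on $V$, a subscript $i$ will denote the coefficient of $y^i$. We have $h_1=0$ and $d\log h_0=-2\omega$.

\begin{lemma}\label{flat}
For $G\in U$ and $u,v\in V$ the function $g=G/Q$ satisfies $\partial_u\partial_vg+2\,\partial_{u\circ v}g=0$.
\end{lemma}

\pf Denote the left side by $\Phi$. If $G\in U_L$, then $g=g_0+O(y^2)$ and $\Phi$ is regular along $L$. If $G=C_L$, then $g=h_0/y+O(y)$. Substituting the three expansions, with $\beta_1=0$ and $d\log h_0=-2\omega$, we see that $\Phi$ has at most a simple pole along $L$. This holds for every line, so $Q\Phi$ is a polynomial of degree $n-1$ for all $G$, and it vanishes on $L$ if $G\in U_L$. As $U=U_L+U_M$ for $L\ne M$, the polynomial $Q\Phi$ vanishes at all the vertices. Hence it is zero.
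\epf

\subsection{Two exponents}

Let $k$ be the least positive integer such that $S_k(q)\ne0$ for some $q\in L$. By Newton's identities $2\le k\le n$. If $S_i(q)=0$ for all $q$ and all $i\le n$ not divisible by $k$, then each set $\{z_M\}$ is invariant under the $k$-th roots of unity, and Proposition \ref{symmetry} holds.

So we assume that there is a least $j$ not divisible by $k$ such that $S_j(q)\ne0$ for some $q$, with $k<j\le n$, and we look for a contradiction. Below $i$ denotes either $k$ or $j$.

Call a positive integer {\it null} if it is less than $j$ and not divisible by $k$. If $i$, or a null integer, is written as a sum of two positive integers, then one of the two is null. By (\ref{mu}) we have $S_a=\mu_a=\beta_a=0$ for null $a$, and $\mu_i$ is a non-zero multiple of $S_i$. So $F_i\ne0$, and $F_i$ has poles exactly at the vertices with $S_i(q)\ne0$. By Newton's identities these vertices have $m_q\ge i+1$.

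Compare the coefficients of $y^{i-2}$ in the $L$-components of $(e\circ e)\circ v=(e\circ v)\circ e$. Only products of terms with indices $0$ and $i$ survive, and we obtain
\begin{equation}\label{ode}
\partial_vF_i=(i-1)\big(\omega(v)F_i-v*F_i\big),\qquad v\in L .
\end{equation}
Suppose that $F_i$ is regular at a vertex $q$. Then the residue of the right side of (\ref{ode}) vanishes, that is, $(m_q-2)F_i(q)=m_qs_q(F_i(q))\tau_q$. Therefore
\begin{equation}\label{regular}
F_i(q)=0\ \text{ if } m_q\ge3,\qquad F_i(q)\in Kq\ \text{ if }m_q=2 .
\end{equation}

The contradiction will come from the functions $\psi_i=\delta(F_i)$. The function $\psi_i$ is homogeneous of degree $-i$. So if it is non-zero, it has $i$ more poles than zeros.

\begin{lemma}\label{poles}
All poles of $\psi_i$ are simple, and they lie at vertices with $m_q=i+1$ and $S_i(q)\ne0$.
\end{lemma}

\pf Write $F=F_i$ and $C=C_L$. We first prove that
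\begin{equation}\label{psi}
\psi_i=-i\,C_i/C_0 .
\end{equation}
Apply Lemma \ref{flat} with $u=v=e$. For $G\in U_L$ it shows by induction that $g_a=0$ for null $a$, and then that $i(i+1)g_i=-2\partial_Fg_0$. Let $Y$ be the function with values in $L^*$ given by $Y(v)=-G_v/Q$. Its components are such functions $g$. By (\ref{syzygy}) we have $h=Y(x)$, and $Y_0=h_0\rho$. Hence $h_a=0$ for null $a$, and
$$i(i+1)h_i=-2(\partial_FY_0)(x)=\big(4\omega(F)+2\rho(F)\big)h_0 .$$
For $g=h/y$ the coefficient of $y^{i-3}$ in the same equation gives
$$i(i-1)h_i=\Big(4\omega(F)+2\sum_q\beta_i/s_q^i\Big)h_0 .$$
The trace of (\ref{ode}) is the identity $\sum_q\mu_i/s_q^i=c(F)$. Subtracting the two equations above, we get
$$i\,h_i/h_0=\rho(F)-c(F)+\sum_qS_i/s_q^i .$$
By Newton's identities $Q'_a=0$ for null $a$, and $i\,Q'_i/Q'_0=-\sum_qS_i/s_q^i$. Since $C=hQ'$, this proves (\ref{psi}).

So the poles are simple, and they lie at vertices with $C_i(q)\ne0$. At the points $q+ye$ identity (\ref{syzygy}) reads $yC=-G_q$, and $G_q$ has multiplicity $m_q$ at $q$. Hence $m_q\le i+1$ at a pole. If $S_i(q)=0$, then $\psi_i$ is regular at $q$ by (\ref{regular}) and Lemma \ref{delta}. So at a pole $S_i(q)\ne0$, and $m_q\ge i+1$.
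\epf

\begin{lemma}\label{cross}
The function $\psi_j$ vanishes at the poles of $\psi_k$, and $\psi_k$ vanishes at the poles of $\psi_j$.
\end{lemma}

\pf At a pole of $\psi_k$ we have $3\le m_q=k+1\le j$. So $F_j$ and $\delta$ are regular there, and $F_j(q)=0$ by (\ref{regular}).

Let $q$ be a pole of $\psi_j$, so that $m_q=j+1\ge4$. Put $\tau=\tau_q$ and $x=q+s\tau$, and write $w=w^\tau\tau+w^qq$ for $w\in L$. The functions $F_i^q$, $(\tau*\tau)^q$ and $(\tau*q)^q$ are regular at $s=0$, while $F_i^\tau=\mu_is^{1-i}+O(1)$, and $\mu_j\ne0$. Since $\psi_j$ has a simple pole, $\delta(\tau)=O(s^{j-2})$. The $q$-component of (\ref{ode}) is
$$\frac{\partial_sF_i^q}{i-1}=\big(\omega(\tau)-(\tau*q)^q\big)F_i^q-(\tau*\tau)^qF_i^\tau .$$
For $i=j$ it gives $(\tau*\tau)^q=O(s^{j-2})$. For $i=k$ it then shows that $\omega(\tau)F_k^q$ is regular, so $F_k^q$ vanishes at $q$. Hence $\psi_k=\delta(\tau)F_k^\tau+\delta(q)F_k^q$ vanishes at $q$, unless $j=k+1$ and $S_k(q)\ne0$.

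Let us exclude this last case. In it the numbers $z_M$ are the roots of $f(z)=z^{k+1}+Az+B$ with $AB\ne0$. Put $z_0=-(k+2)B/(kA)$. By (\ref{ab}) we have $b_M=-kz_M^{k-1}/(2f'(z_M))$. Using $f(z_M)=0$, we find that the numbers of Corollary \ref{dual} are
$$w_M=\frac{b_M}{a_M}=\frac{-kz_M^{k-1}}{(k+2)z_M^k+2A}=-\frac1{k+2}\Big(\frac k{z_M}+\frac2{z_M-z_0}\Big).$$
Here $z_M\ne z_0$, because $a_M\ne0$. The equality $\sum w_M=0$ becomes $kA/B+2f'(z_0)/f(z_0)=0$, or $2z_0f'(z_0)-(k+2)f(z_0)=0$. But the left side equals $kz_0^{k+1}\ne0$.
\epf

If both $\psi_k$ and $\psi_j$ were non-zero, then by Lemmas \ref{poles} and \ref{cross} each would have more poles than the other. So one of them vanishes identically.

\subsection{The vanishing case}

Fix an area form $\det$ on $L$. Let $v$ be the rational vector field on $L$ with $\delta(v)=0$ and $\det(x,v)=1$, and denote the derivative along $v$ by a dot. Put $X=c(v)=\rho(v)$ and $Z=\omega(v)$. These functions have degree $-2$. Since $\det(x,\dot v)=0$, $x*v=nv$, and the trace of $v*$ is $X+Z$, there are functions $H$ and $\gamma$ with
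$$\dot x=v,\qquad \dot v=-Hx,\qquad v*v=(X+Z)v+\gamma x .$$

\begin{lemma}\label{two}
We have $\dot Z+XZ=-(n-1)(H+\gamma)$ and $\dot X+X^2=-(H+n\gamma)$.
\end{lemma}

\pf At $y=0$ the $e$-component of $(v\circ v)\circ e=(v\circ e)\circ v$ is $(\partial_v\omega)(v)+\omega(v*v)=Z^2$. As $\omega(x)=n-1$, this is the first identity.

The function $Y_0=h_0\rho$ has degree $1-2n$. So Lemma \ref{flat}, restricted to $L$, gives
$$\ddot Y_0+2(X+Z)\dot Y_0+(1-2n)(H+2\gamma)Y_0=0 .$$
Evaluate this covector on $x$. From $Y_0(x)=h_0$, $Y_0(v)=Xh_0$ and $\dot h_0=-2Zh_0$ we get
$$\dot Y_0(x)=-(X+2Z)h_0,\qquad \ddot Y_0(x)=(4Z^2+4XZ-2\dot X-2\dot Z-H)h_0 .$$
Hence $\dot X+\dot Z+X(X+Z)=-nH-(2n-1)\gamma$. Subtract the first identity.
\epf

Near any point $q$ of $L$ write $x=q+s\tau$ with $\det(q,\tau)=1$. Then $v=\tau-\delta(\tau)x/n$. So $X$ and $Z$ have at most simple poles, and only at the vertices. Let $c_q$ and $\delta_q$ be the residues of $c(\tau)$ and $\delta(\tau)$. Thus $c_q$ is $1$ at the vertices and $0$ elsewhere, and $\delta_q\ne0$ exactly at the double vertices. If a non-zero homogeneous function $f$ satisfies $\dot f=-\lambda Xf$, then comparing residues we find
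\begin{equation}\label{order}
\ord_qf\equiv\big(\deg f+\lambda(n+1)\big)\delta_q/n-\lambda c_q .
\end{equation}
Let $d\ge1$ be the number of double vertices on $L$, and let $\sigma=n+1-d$ be the number of the other vertices.

\begin{lemma}\label{zero}
Suppose that $\psi_i=0$. Then $S_i(q)\ne0$ at all vertices with $m_q\ge3$, we have $n=i(\sigma-1)+1$, and $\delta_q=n/d$ at all double vertices.
\end{lemma}

\pf Put $\kappa=i-1$. We have $F_i=bv$, where $b=\det(x,F_i)$ has degree $1-\kappa$. Equation (\ref{ode}) becomes
\begin{equation}\label{bH}
\dot b=-\kappa Xb,\qquad H=\kappa\gamma .
\end{equation}
The function $b$ has poles of order $\kappa\le m_q-2$ at the vertices with $S_i(q)\ne0$, and no other poles. By (\ref{count}) it has at most $2n-1-\kappa$ zeros.

At a double vertex $q$ the field $v$ has a simple pole in the direction $q$. So the leading term of $F_i$ is proportional to $q$, and (\ref{ode}) shows that its order is $\equiv0$. Thus $\ord_qb\equiv1$. By (\ref{order}), $\ord_qb\equiv-\kappa$ at the other vertices, and $\ord_q b\equiv0$ at the remaining points. The characteristic is $0$ or at least $2n-1$, and $d\ge1$. So the bound on the number of zeros turns all three congruences into equalities of integers.

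This proves the first claim, and gives $d=\kappa(\sigma-1)+1$. It follows that $n=i(\sigma-1)+1$ and $1+\kappa n=id$. At a double vertex (\ref{order}) now reads $1\equiv id\,\delta_q/n-\kappa$, so $\delta_q=n/d$.
\epf

\noindent{\bf Proof of Proposition \ref{symmetry}.} Suppose that $\psi_j=0$. By Lemma \ref{zero} no vertex on $L$ has multiplicity $k+1$. So $\psi_k$ has no poles and vanishes as well. Then $n-1=k(\sigma-1)=j(\sigma-1)$, which is absurd.

Hence $\psi_j\ne0$ and $\psi_k=0$. By Lemma \ref{poles} at least $j$ vertices on $L$ have multiplicity $j+1$, so $\sigma\ge j\ge3$. By Lemma \ref{zero} we have $n+k-1=k\sigma$ and $d\ge\sigma$. By (\ref{bH}) and Lemma \ref{two},
$$\dot Z+XZ=-k(n-1)\gamma,\qquad \dot X+X^2=-k\sigma\gamma .$$
So the function $f=\sigma Z-(n-1)X$ of degree $-2$ satisfies $\dot f=-Xf$. Suppose that $f\ne0$. By (\ref{order}) its order at a double vertex is $\equiv(n-1)/d-1=(\sigma-2)/d$, which is neither $-1$ nor $0$. As $f$ has at most simple poles, it vanishes at all double vertices. Then $f$ has at least $d\ge\sigma$ zeros and at most $\sigma$ poles, which is impossible in degree $-2$.

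Thus $f=0$. Taking residues, we see that all vertices on $L$ that are not double have the same multiplicity, which must be $j+1$. By (\ref{count}) we get $\sigma(j-1)=2k(\sigma-1)$. So $\sigma$ divides $2k$. Since $\sigma\ge j>k$, it follows that $\sigma=2k$ and $j=2k$. This contradicts the choice of $j$.
\epf

\section{Proofs of Theorems \ref{main} and \ref{blocking}}

\noindent{\bf Proof of Theorem \ref{main}.} By Propositions \ref{dichotomy} and \ref{symmetry}, each line of $\A$ is the mirror of a reflection of finite order that preserves $\A$. Let $\Gamma\subset GL(V)$ be generated by these reflections. Since $m_q\le n+1$, the arrangement contains four lines in general position. So $\Gamma$ has finite image in $PGL(V)$. Its determinants form a finite group too, hence $\Gamma$ is finite.

Suppose that $K$ has characteristic $p>0$ and that $\Gamma$ has an element of order $p$. This element is unipotent, and it has an orbit of $p$ lines in $\A$. These lines are not concurrent, as $p>n+1$. So the element is a single Jordan block. It fixes only one line, and the lines of the orbit are tangent to a conic. Since $3n<2p$, we get $p\ge3n-1$. Then each line of the orbit has at least $p-1>n+1$ vertices, a contradiction. So $|\Gamma|$ is invertible in $K$.

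Consider an orbit of mirrors of $\Gamma$ and the product of their equations. A reflection in $\Gamma$ fixes this product if and only if its mirror is outside the orbit. So the orbit contains the mirror of a generator. Hence $\A$ is the set of all mirrors of $\Gamma$. The group $\Gamma$ is irreducible, for otherwise all its mirrors but at most one would be concurrent.

For a group of order invertible in $K$, representations over $K$ correspond to representations over $\mathbb C$, and this correspondence preserves the dimensions of fixed spaces of subgroups \cite[\S15.5]{Se}. By the Shephard--Todd classification \cite{ST}, $\Gamma$ is one of the groups $G(r,s,3)$, $G_{23},\dots,G_{27}$. This gives the list. Conversely, each listed arrangement comes from a group of order invertible in $K$. So it has the same incidences as over $\mathbb C$, where it has Hirzebruch property \cite{Hir}.
\epf

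To apply the theorem to blocking sets we pass to the dual plane. The next lemma goes back to the work of R\'edei and Blokhuis, see \cite{B}. We include a proof by their method.

\begin{lemma}\label{cover}
Let $p=2n-1\ge5$ be a prime. The arrangement dual to a non-trivial blocking set of size $3n$ in $PG(2,p)$ has Hirzebruch property.
\end{lemma}

\pf The form $Q$ vanishes at all rational points. Their ideal is generated by the forms $x_i^px_j-x_ix_j^p$. So $Q=\det(x^p,x,\theta)$, where $x^p=(x_1^p,x_2^p,x_3^p)$ and $\theta$ is a vector of forms of degree $n$. Put $G_v=\det(v,x,\theta)$. At rational points we have $G_v=-\partial_vQ$.

Choose rational coordinates in which a given line $L$ is $x_3=0$, and let $G_1,G_2,G_3$ correspond to the basis vectors. The forms $G_1,G_2$ have $p+1>n+1$ zeros on $L$, so $G_1=x_3A$ and $G_2=x_3B$. A rational point of $L$ is a zero of $G_3$ exactly when it is a vertex. By Blokhuis' bound the blocking set is minimal, so some rational point of $L$ is not a vertex. Hence $L$ has at most $n+1$ vertices.

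On $L$ we have $Q/x_3=x_1^pA+x_2^pB$. If $A|_L$ and $B|_L$ were dependent, some vertex would lie on $p+1$ lines, and the blocking set would contain a line. So their Jacobian is a non-zero form of degree $2n-2$. The Jacobians of $Q/x_3$ with $B$ and with $A$ are, up to sign, its products with $x_1^p$ and $x_2^p$. So it vanishes to order at least $m_q-2$ at each vertex $q$. As $\sum_{q\in L}(m_q-1)=3n-1$, the line $L$ has at least $n+1$ vertices.
\epf

\noindent{\bf Proof of Theorem \ref{blocking}.} Put $n=(p+1)/2$. Consider $3n$ rational lines with Hirzebruch property and $N$ vertices. They cover $N+3n(n-1)$ of the $4n^2-2n+1$ rational points. So they are dual to a blocking set if and only if $N=n^2+n+1$, and this set is non-trivial because $m_q\le n+1$.

By Lemma \ref{cover} it remains to go through the list of Theorem \ref{main}. The Ceva, Klein and Valentiner arrangements have $n^2+3$, $49$ and $201$ vertices, and are excluded. For the icosahedral arrangement $2n-1=9$ is not prime. The extended Ceva arrangement, the Hesse arrangement $(p=7)$ and the extended Hesse arrangement $(p=13)$ have $n^2+n+1$ vertices. They are defined over $\mathbb F_p$, which contains the required roots of unity. Finally, a projective equivalence between two such arrangements of rational lines is defined over $\mathbb F_p$, since it is determined by four lines in general position.
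\epf

\section{Discussion}\label{discussion}

{\bf The bound on the characteristic.} Theorem \ref{main} needs a bound that is linear in $n$. In characteristic $p$ consider the $3p$ affine lines
$$x=a,\qquad y=a,\qquad x+y=a\qquad(a\in\mathbb F_p).$$
Each of them has $p$ vertices in the affine plane and one at infinity. So this arrangement has Hirzebruch property with $n=p$, and it is not in the list. Thus the bound $p\ge 2n-1$ is optimal up to a factor of two.

Our argument says nothing about the primes between $n$ and $2n-1$. The field $(x_1^p,x_2^p,x_3^p)$ is doubly tangent to every line defined over $\mathbb F_p$, so in this range the vanishing used in Lemma \ref{atleast} can fail.

\begin{problem}
Describe the arrangements of $3n$ lines with Hirzebruch property in characteristic $p$ for $n<p<2n-1$.
\end{problem}

\end{document}
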